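# Convergence of the square subdivision graph distance to the supercritical Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be a whole-plane Gaussian free field and let $Q>0$. Subdivide the dyadic squares of the plane until each has Liouville quantum gravity (LQG) size at most $\epsilon$. Gwynne, Holden, Pfeffer and Remy proposed the adjacency graph of this tiling as a discrete model of LQG with matter central charge $25-6Q^2$. We prove that its graph distance, multiplied by $\epsilon^\xi$, converges in probability to a constant multiple of the LQG metric with parameter $\xi$, where $Q=Q(\xi)$. The main interest is the supercritical phase $Q<2$, in which the tiling is not locally finite and even the existence of the distance exponent was open. The proof combines a percolation argument for chunks of a given quantum size with a resampling argument along geodesics.

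## 1. Introduction

### 1.1. Overview

Liouville quantum gravity (LQG) is a family of random surfaces built from the Gaussian free field (GFF). It is indexed by a background charge $Q>0$, or equivalently by the matter central charge $25-6Q^2$. For $Q\ge2$ the surface has an area measure and a metric which induces the Euclidean topology. In the supercritical phase $Q\in(0,2)$ the construction of the area measure breaks down, and the geometry has been approached in two ways.

The first is discrete. Gwynne, Holden, Pfeffer and Remy [GHPR] subdivide dyadic squares until they all have about the same LQG size, and study the adjacency graph of the tiling. For $Q<2$ they show that its balls grow faster than any power, while the distance between two fixed points lies between two different powers of the mesh.

The second is a continuum metric. Ding and Gwynne [DG1, DG2] prove that Liouville first passage percolation (LFPP) with any parameter $\xi>0$ converges to a metric $D_h$ with a background charge $Q(\xi)$. When $Q(\xi)<2$, there is a dense set of singular points at infinite distance from all other points.

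The two constructions are expected to describe the same geometry [GHPR, DG1]. This article proves that they do.

### 1.2. Main result

Fix $\xi>0$ and let $Q=Q(\xi)$. Every $Q>0$ arises in this way [DG1, DGS]. Let $h$ be a whole-plane GFF, write $h_r(z)$ for its circle averages, and normalize so that $h_1(0)=0$. For a closed dyadic square $S$ with side length $|S|$ and center $v_S$, set
$$M_h(S)=|S|^Q e^{h_{|S|/2}(v_S)}.$$
A *tile* is a maximal dyadic square with $M_h(S)\le\epsilon$. Two tiles are adjacent if they share a nontrivial segment. Let $d_\epsilon(z,w)\in[1,\infty]$ be the least number of tiles in a chain of adjacent tiles whose first member contains $z$ and whose last member contains $w$.

We use the notion of convergence from [DG1, DG2]. Functions $f_n$ on $\mathbf C^2$ converge to $f$ in the *lower semicontinuous sense* if, for every $x$, we have $\liminf f_n(x_n)\ge f(x)$ for all sequences $x_n\to x$, and $f_n(x_n)\to f(x)$ for at least one. Convergence in probability means that every sequence has a subsequence along which this holds a.s.

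**Theorem 1.1.** *There is a constant $C_*\in(0,\infty)$, depending only on $\xi$, such that $\epsilon^\xi d_\epsilon\to C_*D_h$ in probability in the lower semicontinuous sense as $\epsilon\to0$. Moreover, $\epsilon^\xi d_\epsilon(z,w)\to C_*D_h(z,w)$ in probability for each fixed $z,w\in\mathbf C$.*

In particular, the distance exponent exists and equals $\xi$, and there is no slowly varying correction. We do not identify $C_*$ or the function $Q(\xi)$.

### 1.3. Outline and proof strategy

The notion of good chunks comes from Miller's work on the chemical distance in conformal loop ensembles [Mil]. There the surface is cut into chunks according to their quantum size, and the good chunks are shown to form a highly supercritical percolation. When a path of good chunks meets an obstacle, the construction is restarted around it, and the restarts are too rare to matter. No variance estimate is needed.

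In [Mil] the chunks come from a Markovian SLE exploration, which is not available here. In Section 3 we use an induction on the quantum size. The obstacles are the bad chunks, and the chunks that are too large because they lie near a singular point. Going around them costs a relative error which is summable over the levels of the induction. This gives three things:

- upper and lower bounds on $\epsilon^\xi d_\epsilon$ by constant multiples of $D_h$;
- a finite-size criterion for the best upper constant $C_*$;
- a lower bound on the number of good chunks met by any path.

In Section 4 we show that $C_*$ is also the best lower constant. Otherwise there would be shortcuts with positive probability. By modifying the field in good chunks, we show that geodesics would then use shortcuts at a positive rate, and the finite-size criterion would improve $C_*$. Section 5 completes the proof.

### 1.4. Relationship with other work

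For $Q>2$, the related Liouville graph distance has an exponent [DZZ] and subsequential limits [DD]. As noted in [DFGPS], Weyl scaling is hard to verify for such limits, so the uniqueness theorems of [GM2, DG2] do not apply directly. The reason is that adding a constant to $h$ changes $\epsilon$. We avoid this by modifying the field only in chunks of a prescribed quantum size. Metric limits for FK maps, whose central charge is at most $1$, have recently been announced [OAI].

Several other ideas are borrowed.

- Comparing optimal Lipschitz constants by steering a geodesic with bump functions is due to Gwynne and Miller [GM2]; see also [DG2].
- Counting local modifications along a geodesic goes back to van den Berg and Kesten [BK].
- Lemma 3.4 is a variant of the regularity estimates of [DG3].
- The bridge decomposition in Lemma 4.2 is that of Hammersley and Welsh [HW].

The chunk percolation of [Mil] has also been applied to the Liouville heat kernel [AKKM].

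### 1.5. Notation

We write $B(z,r)$ for the open disk, $B_r=B(0,r)$, and $K^\rho$ for the open $\rho$-neighborhood of $K$. A path $P'$ is a *$\rho$-shadow* of a path $P$ if it lies in $P^\rho$ and its endpoints are within $\rho$ of the corresponding endpoints of $P$. Diameters are Euclidean, and $\operatorname{len}$ denotes $D_h$-length. Sub-paths are *non-overlapping* if their time intervals have disjoint interiors.

## 2. Preliminaries

### 2.1. The LQG metric

We use the following properties of $D=D_h$ from [DG2, Pf]. The first four hold for a whole-plane GFF plus a continuous function.

1. $D$ is a lower semicontinuous length metric with values in $[0,\infty]$.
2. The lengths of paths in an open set $U$ are determined by $h|_U$.
3. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$.
4. $D_h(r\cdot+z,r\cdot+z)=D_{h(r\cdot+z)+Q\log r}$.
5. Let $K_1,K_2$ be disjoint nontrivial continua in a connected open set $U$. For a whole-plane GFF with zero average on a given circle, the distance from $K_1$ to $K_2$ within $U$ has finite moments of all positive and negative orders.

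These have some standard consequences. Paths of diameter at least $\rho$ which meet a given bounded set have lengths bounded away from zero. The distance from a bounded set to $\partial B_R$ tends to infinity with $R$. Disjoint closed disks $O_1,O_2$ are joined by a geodesic. Finally, $D(K_1^\rho,K_2^\rho)\uparrow D(K_1,K_2)$ as $\rho\downarrow0$ for compact $K_1,K_2$.

For a subset $K$ of a finite union of paths of finite length, let $|K|$ be its one-dimensional Hausdorff measure with respect to $D$. If $K$ is a continuum, we call it a *network*. Any two points of a network are joined within it by a path of length at most $|K|$ [AO].

### 2.2. Tiles and chunks

Put $\eta=\epsilon^\xi$, and call $\mathfrak m(S)=M_h(S)^\xi$ the *weight* of $S$. For a compact set $K$, let $T_\eta(K)$ be $\eta$ times the least number of dyadic squares of weight at most $\eta$ whose union contains $K$ in its interior. This is subadditive in $K$. The number of squares needed decreases when $\eta$ increases or the weights decrease.

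For two sets, let $T_\eta(O_1,O_2)=\eta\inf_{O_1\times O_2}d_\epsilon$. Then $T_\eta(O_1,O_2)\le T_\eta(P)$ for every path $P$ from $O_1$ to $O_2$. Conversely, a chain of tiles can be followed by a polygonal path. Almost surely, the tiles meeting a bounded set have diameters tending to zero as $\eta\to0$.

Define
$$\mathfrak s(z,r)=r^{\xi Q}e^{\xi h_{32r}(z)}.$$
A *chunk* is a pair $b=(z,r)$, where the radius $r$ is a power of $2$ and the center $z$ is in $r\mathbf Z^2$. Its *size* is $\mathfrak s(b)$. We write $B_j(b)=B(z,jr)$, and let $h^b$ be the restriction of $h(z+r\cdot)-h_{32r}(z)$ to $B_{32}$.

Let $g$ be a whole-plane GFF with $g_{32}(0)=0$. Then $h^b$ has the law of $g|_{B_{32}}$. In $B_{32}(b)$, lengths and the weights of squares of side at most $r$ equal $\mathfrak s(b)$ times the corresponding quantities for $h^b$.

### 2.3. Frames

The *fill* of a planar continuum is the complement of its unbounded complementary component.

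**Lemma 2.1.** *Suppose that the fills of finitely many continua have connected union. Then the continua whose fills are maximal under inclusion have connected union.*

*Proof.* The fills of two disjoint continua are disjoint or strictly nested. So if two maximal fills intersect, the continua themselves intersect. $\square$

A *frame* at $(z,\rho)$ is a union of four paths which cross the rectangles $z+\rho i^j([-3,3]\times[1,2])$, $0\le j\le3$, in the long direction. It is connected, lies in $B(z,4\rho)\setminus B(z,\rho)$, and its fill contains $B(z,\rho)$. If each of the four paths is replaced by a $\rho/10$-shadow, the union is still connected and its fill contains $B(z,0.9\rho)$.

Let $\operatorname{fr}(z,\rho)$ be the infimum of the total length of a frame. We treat this infimum as attained, since arbitrarily small errors will not matter. Let $\operatorname{cr}(z,\rho)=D(\partial B(z,\rho),\partial B(z,2\rho))$.

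### 2.4. Regularity estimates

**Lemma 2.2.** *There is a power of two $L$ such that the following holds. If $b,b'$ have radius $r$ and their centers are at least $Lr$ apart, and $E,E'$ are events determined by $h^b,h^{b'}$ respectively, then $\mathbf P[E\cap E']\le(\mathbf P[E]\mathbf P[E'])^{2/3}$.*

*Proof.* Take $r=1$. Let $\phi,\phi'$ be test measures of total mass zero supported in the closures of $B_{32}(b)$ and $B_{32}(b')$. The logarithmic potential of $\phi'$ is harmonic in $B_{L/2}(b)$, so the fraction of its Dirichlet energy in $B_{64}(b)$ is $O(L^{-2})$. Subtracting its mean there and applying a cutoff shows that $(h,\phi)$ and $(h,\phi')$ have correlation $O(1/L)$. Choose $L$ so that this is at most $1/2$. Gaussian hypercontractivity [Jan] then gives $\mathbf E[FF']\le\|F\|_{3/2}\|F'\|_{3/2}$ for functions $F$ of $h^b$ and $F'$ of $h^{b'}$. $\square$

We call a radius *admissible* if it is a power of $2^8$.

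**Lemma 2.3.** *There are $A,\beta\ge1$ such that for each $\delta>0$ and all large $k$, with $r=2^{-k}$, the following event $\mathsf R_k$ for $g$ has probability at least $1-r^{101}$. Here $z,z'$ range over $r^2\mathbf Z^2\cap B_{12}$, and $\rho,\rho'$ range over the powers of two in $[r^2,1/2]$.*

- *(R1) The ratios $\operatorname{cr}(z,\rho)/\mathfrak s(z,\rho)$ and $\operatorname{fr}(z,\rho)/\mathfrak s(z,\rho)$ lie in $[r^\delta,r^{-\delta}]$. Also $\operatorname{fr}(0,2)\le r^{-\delta}$.*
- *(R2) If $\rho/\rho'$, $\rho'/\rho$ and $|z-z'|/\rho$ are at most $10^3L$, then $\mathfrak s(z',\rho')\le r^{-\delta}\mathfrak s(z,\rho)$. Also $\mathfrak m(S)\le r^{-\delta}\mathfrak s(z,\rho)$ if $|S|=\rho$ and $S$ meets $B(z,10\rho)$.*
- *(R3) $\mathfrak s(z,\rho)\ge r^\beta$. Also $\mathfrak m(S)\ge r^\beta$ if $S$ meets $B_{12}$ and $r\le|S|\le1$.*
- *(R4) For each $z$, at least three quarters of the admissible $\rho\in[r^{1/2},r^{1/4}]$ satisfy $\operatorname{fr}(z,\rho)\le A\operatorname{cr}(z,\rho)$.*

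*Proof.* There are polynomially many conditions in $1/r$. By scaling, property 5 and Gaussian tails, each condition in (R1) and (R2) fails with superpolynomially small probability. The Gaussian variables in (R3) have variance $O(k)$, so a large $\beta$ suffices.

The event in (R4) for a given $\rho$ depends only on the field modulo constants in $B(z,5\rho)\setminus B(z,\rho/2)$, and its probability tends to $1$ as $A\to\infty$. By [GM1, Lemma 3.1], for any $u>0$, if such events in $n$ disjoint concentric annuli of geometrically decreasing radii are each likely enough, then at least $3n/4$ of them occur except with probability $O(e^{-un})$. $\square$

Fix $\chi>0$ such that $(3A/(3A+1))^{k/100}\le r^\chi/A$ for large $k$. Set
$$a=\min(\chi,10^{-2})/10,\qquad p=20\beta,$$
and take $\delta$ much smaller than $a$. The constants in $O(\delta)$ below are universal.

**Lemma 2.4.** *Fix $\ell,\omega,\rho_+>0$. For $\rho_-$ small, the following holds for $g$ with probability as close to $1$ as desired. Every $x\in\overline B_4$ which lies on a path of diameter at least $1$ and length at most $\ell$ belongs to a disk $B(z,\rho/4)$ with $\rho\in[\rho_-,\rho_+]$ and $\operatorname{fr}(z,\rho)\le\omega$. The pair $(z,\rho)$ can be taken from a deterministic finite set.*

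*Proof.* On $\mathsf R_k$, take a grid point $z$ within $r^2$ of $x$. The path crosses at least $k/50$ disjoint annuli satisfying (R4). One of them has $\operatorname{fr}\le50A\ell/k$. $\square$

## 3. Percolation of good chunks

### 3.1. Setup and main statements

When we work with $g$ in this section, only squares of side at most $1$ are allowed in $T_\eta$. Let $\mathsf U(C,\theta,\eta)$ be the event that every path $P\subset\overline B_2$ with $\operatorname{len}(P)\le1/\theta$ has a $\theta$-shadow $P'$ with
$$T_\eta(P')\le C(\operatorname{len}(P)+\theta).$$
We define $C_*$ as the infimum of those $C$ for which $\mathbf P[\mathsf U(C,\theta,\eta)]\to1$ as $\eta\to0$, for every $\theta>0$.

**Proposition 3.1.** *(i) We have $C_*<\infty$.*

*(ii) Let $C>0$. Suppose that for every $\theta>0$ and every finite $F\subset(0,1]$ there is $\eta_0\le\min(1,C)$ such that $\mathbf P[\mathsf U(C,\theta,\eta_0u)]\ge1-\theta$ for all $u\in F$. Then $C_*\le C$.*

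Given an event $\mathcal G$ for $g|_{B_{32}}$, call a chunk $b$ *good* if $h^b\in\mathcal G$. A *traversal* of $b$ is a path joining $\overline B_1(b)$ and $\partial B_3(b)$.

**Proposition 3.2.** *There are $\pi_0>0$ and $C_0<\infty$ with the following property. If $\mathbf P[\mathcal G]\ge1-\pi_0$, then a.s., for all $R,\rho>0$ and all sufficiently small $\eta$, every path $P\subset B_R$ satisfies the following, where $\Lambda=D(B(P(0),\rho),B(P(1),\rho))$.*

1. *If $P$ is a concatenation of $m$ paths, each contained in a tile, then $\Lambda\le C_0\eta m$.*
2. *$P$ contains at least $\Lambda/(C_0\eta)$ non-overlapping traversals of good chunks with radius at most $\rho$ and size at least $\eta$.*

**Corollary 3.3.** *We have $C_*>0$. For each $R,\theta>0$, with probability tending to $1$ as $\eta\to0$, every path $P\subset B_R$ with $\operatorname{len}(P)\le1/\theta$ has a $\theta$-shadow $P'$ with $T_\eta(P')\le C_*\operatorname{len}(P)+\theta$.*

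The last two statements hold for any choice of the additive constant in $h$. We first prove two deterministic lemmas for getting around obstacles, and then carry out the induction. Throughout, $r=2^{-k}$ and $k$ is large.

### 3.2. Getting around obstacles

**Lemma 3.4.** *Assume $\mathsf R_k$. Let $P\subset\overline B_2$ satisfy $\operatorname{len}(P)\le r^{-a}$ and $|P(0)-P(1)|\ge r^{1/10}/2$. Then $P$ has an $r^{1/10}/2$-shadow $P_1$, of diameter at least $r^{1/10}/4$, with $\operatorname{len}(P_1)\le\operatorname{len}(P)$ and the following property. Every chunk $b$ of radius $r$ centered within $100Lr$ of $P_1$ has $\mathfrak s(b)\le r^{5a}$, and the length of $P_1$ in $B_4(b)$ is at most $r^{-O(\delta)}\mathfrak s(b)$.*

*Proof.* Weight the length element by $\exp(\operatorname{dist}(\cdot,P)/r^{1/5})$. Let $P_0$ minimize the weighted length from $P(0)$ to $P(1)$, up to an error $r^{\beta+1}$. Its weighted length is at most $\operatorname{len}(P)+r^{\beta+1}$. Crossing an annulus of radius $r$ costs at least $r^{\beta+\delta}$, so $P_0$ stays within $r^{1/10}/4$ of $P$.

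Let $P_1$ be the part of $P_0$ between its last exit from $B(P(0),r^{1/10}/8)$ and its next entrance to $B(P(1),r^{1/10}/8)$. The discarded part has length more than $r^{\beta+1}$, so $\operatorname{len}(P_1)\le\operatorname{len}(P)$.

Let $z$ be the center of $b$, and let $\ell(\rho)$ be the length of $P_0$ in $B(z,\rho)$. For $r\le\rho\le r^{1/4}$, both endpoints of $P_0$ lie outside $B(z,4\rho)$, and the weight varies by a factor less than $2$ on this disk. Rerouting $P_0$ along a frame therefore gives
$$\ell(\rho)\le3\operatorname{fr}(z,\rho).$$
With $\rho=4r$, this is the claimed length bound.

If $\rho$ satisfies (R4), then $\ell(\rho)\le3A(\ell(2\rho)-\ell(\rho))$. Iterating gives $\ell(r^{1/2})\le2r^{\chi-a}$. Since $P_0$ crosses the annulus of radius $128Lr$ about $z$, (R1) and (R2) give $\mathfrak s(b)\le r^{\chi-a-O(\delta)}\le r^{5a}$. $\square$

**Lemma 3.5.** *Assume $\mathsf R_k$. Let $K$ be a compact subset of a finite union of paths of finite length, with $|K|\le r^{-\delta}$. Let $J$ be a family of at most $r^{-3a}$ closed disks with centers in $r^2\mathbf Z^2$ and radii at most $2Lr$. Suppose that $\mathcal K=K\cup\bigcup J$ is a continuum in $B_3$ of diameter at least $1/4$. Then there is a network $K'\subset B_4$ whose fill contains $\mathcal K$, with $|K'|\le|K|+r^a$.*

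*Proof. Step 1. Finding an isolated disk.* Let $X$ be the set of centers and put $\rho_i=2^{-8i-4}$. Start from any $z_{-1}\in X$.

If $X\cap B(z_i,\rho_i/2)\subset B(z_i,2\rho_{i+1})$, set $z_{i+1}=z_i$. Otherwise pick $z'\in X$ in the former disk but not the latter. The disks of radius $\rho_{i+1}$ about $z_i$ and $z'$ are disjoint subsets of $B(z_i,\rho_i)$. Let $z_{i+1}$ be the center of the one containing fewer points of $X$.

The second case halves the number of points, so it occurs at most $3ak$ times. Let $z=\lim z_i$. Whenever the first case occurs, no point of $X$ is at distance between $3\rho_{i+1}$ and $127\rho_{i+1}$ from $z$, and $16\rho_{i+1}$ is admissible. Hence at least $k/50$ admissible radii $\rho\in[r^{1/2},r^{1/4}]$ satisfy (R4) and are such that no disk of $J$ meets $B(z,5\rho)\setminus B(z,\rho/2)$.

*Step 2. Removing it.* Put $\ell(\rho)=|K\cap B(z,\rho)|$. For each of these radii, $K$ crosses the annulus, so
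$$\operatorname{fr}(z,\rho)\le A(\ell(2\rho)-\ell(\rho)).$$
Either $\operatorname{fr}(z,\rho)\le\ell(\rho)$ for one of them, or $\ell(\rho)\le\frac A{A+1}\ell(2\rho)$ for all of them. In the second case the smallest has $\operatorname{fr}(z,\rho)\le r^\chi|K|$.

In both cases, add the frame to $\mathcal K$ and delete the rest of its fill. The result is a continuum whose fill contains $\mathcal K$. It has fewer disks, and $|K|$ has increased by at most $r^\chi|K|$. Repeat until no disk is left. The total increase is at most $2r^{\chi-3a-\delta}\le r^a$. $\square$

### 3.3. The induction

For $P\subset\overline B_2$, let $n_\eta(P)$ be either of the following two counts:

- the maximal number of non-overlapping sub-paths, none of which lies in a single dyadic square of side at most $1$ and weight at most $\eta$;
- the maximal number of non-overlapping traversals of good chunks with radius at most $1/32$ and size at least $\eta$.

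Both are determined by $g|_{B_{32}}$ and are nonincreasing in $\eta$.

They are also superadditive in the following sense. Let $P_i\subset\overline B_2(b_i)$ be non-overlapping sub-paths of $P$, where the chunks $b_i$ have radius $r$. Let $n_i$ be the count for $P_i$ computed with $h^{b_i}$ and parameter $\eta/\mathfrak s(b_i)$. If no dyadic square meeting $B_3$ with side in $(r,1]$ has weight at most $\eta$, then
$$n_\eta(P)\ge\sum_i n_i.\tag{3.1}$$

Fix $C>0$, $\eta_0\le\min(1,C)$ and $k_0$. Put $I_k=\eta_0[2^{-p(k+1)},2^{-pk}]$. Let $C_k=C$ for $k<k_0$, and $C_k=(1+2^{-ak/2})C_{k-1}$ for $k\ge k_0$. These constants have a finite limit $C_\infty$. We define two events for $g$.

- $\mathsf U_k$: for all $\eta\in I_k$, every $P\subset\overline B_2$ with $\operatorname{len}(P)\le r^{-a}$ has an $r^{1/10}$-shadow $P'$ with $T_\eta(P')\le C_k(\operatorname{len}(P)+r^a)$.
- $\mathsf L_k$: for all $\eta\in I_k$ and every $P\subset\overline B_2$ with $|P(0)-P(1)|\ge1/4$, some network $K\subset B_{10}$ has both endpoints of $P$ in its fill and satisfies $|K|\le C_k\eta n_\eta(P)+r^a$.

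**Lemma 3.6.** *Let $k_0$ exceed a constant which does not depend on $C$, $\eta_0$ or $\mathcal G$. If $\mathbf P[\mathsf U_k^c]\le2^{-100k}$ for $0.9k_0\le k<k_0$, then the same bound holds for all $k\ge k_0$. The same is true for $\mathsf L_k$.*

*Proof. Step 1. Bad chunks are confined to one disk.* Assume the bound below level $k$. Call a chunk $b$ of radius $r$ centered in $B_3$ *bad* if $h^b$ fails the event in question at some level in $[0.9k,k)$. This has probability at most $kr^{90}$.

By Lemma 2.2, the probability that two bad chunks have centers at least $Lr$ apart is $O(r^{-4}k^{4/3}r^{120})$. So with probability at least $1-r^{100}$, the event $\mathsf R_k$ holds and all bad centers lie in a single disk $B(z_0,Lr)$ with $z_0\in r\mathbf Z^2$. We show that the level $k$ event then holds.

Fix $\eta\in I_k$. By the choice of $p$,
$$\eta/u\in\bigcup_{0.9k\le k'<k}I_{k'}\qquad\text{for all }u\in[r^\beta,r^a].\tag{3.2}$$
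So the induction hypothesis applies in every chunk which is not bad and has size at most $r^a$.

*Step 2. The event $\mathsf U_k$.* If $|P(0)-P(1)|<r^{1/10}/2$, use a constant path inside a nearby square of weight at most $\eta$. Its cost is $\eta\le Cr^a$.

Otherwise take $P_1$ from Lemma 3.4. If $P_1$ meets $B(z_0,2Lr)$, reroute it along the frame at $(z_0,2Lr)$, and delete any initial or final part enclosed by the frame. This frame has length at most $r^{-O(\delta)}\mathfrak s(z_0,r)\le r^a$. We obtain a path $P_2$ which avoids $B(z_0,2Lr)$ and has $\operatorname{len}(P_2)\le\operatorname{len}(P)+r^a$.

Cut $P_2$ at the successive times at which it has moved a distance $r/4$, and discard the last incomplete step. Let $\ell_i$ be the length of step $i$, and let $b_i$ be the chunk of radius $r$ nearest to its start. Then $b_i$ is not bad and $\mathfrak s(b_i)\le r^{5a}$. By Lemma 3.4, (R1) and (R2), the ratio $\ell_i/\mathfrak s(b_i)$ lies between $r^{O(\delta)}$ and $r^{-O(\delta)}$.

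Let $\rho$ be a power of two comparable to $r^{1.05}$. Step $i$ crosses at least a constant times $r/\rho$ disjoint annuli of radius $\rho$, centered at grid points within $r^2$ of it. We can thus choose a time $s_i$ in step $i$ and a grid point $z_i$ within $r^2$ of $P_2(s_i)$ such that
$$\operatorname{fr}(z_i,\rho)\le r^{0.05-O(\delta)}\ell_i.$$

Apply the induction hypothesis in $b_i$ to $P_2|_{[s_i,s_{i+1}]}$ and to the four paths of this frame. The length restriction holds because $O(\delta)<0.9a$. The shadows are within $r^{1.09}\ll\rho$ of the original paths. Each incurs an additive error of at most
$$C_{k-1}r^{0.9a}\mathfrak s(b_i)\le C_{k-1}r^{0.9a-O(\delta)}\ell_i.$$

The fills of all these shadows have connected union. By Lemma 2.1, the union of the shadows contains a path $P'$ which is an $O(r)$-shadow of $P_2$. Summing the costs gives $T_\eta(P')\le C_k\operatorname{len}(P_2)$, as required.

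*Step 3. The event $\mathsf L_k$.* If $C_k\eta n_\eta(P)\ge r^{-\delta}$, use the frame at $(0,2)$. Otherwise cut $P$ at the successive times at which it has moved a distance $r/2$. This gives pieces $P_i\subset\overline B_2(b_i)$, and (3.1) applies by (R3).

Consider a complete piece whose chunk is not bad.

- If $\mathfrak s(b_i)\le r^a$, the induction hypothesis gives a network $K_i$ with $|K_i|\le C_{k-1}\eta n_i+r^{0.9a}\mathfrak s(b_i)$. Its diameter is at least $r/2$, so $|K_i|\ge r^{O(\delta)}\mathfrak s(b_i)$. Hence $|K_i|\le C_k\eta n_i$.
- If $\mathfrak s(b_i)>r^a$, apply the hypothesis with the larger parameter $\eta r^{-a}$ in place of $\eta/\mathfrak s(b_i)$. Monotonicity of the count and the same lower bound on networks give $C_k\eta n_i\ge r^{a+O(\delta)}$. So there are at most $r^{-2a}$ such pieces.

Cover each piece of the second kind, and the last incomplete piece, by the disk $\overline B_2(b_i)$. Cover the pieces with bad chunks by $\overline B(z_0,2Lr)$.

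The fills of these disks and of the $K_i$ have connected union containing $P(0)$ and $P(1)$. Apply Lemma 2.1 and then Lemma 3.5. This produces the required network. $\square$

### 3.4. Proofs of the main statements

*Proof of Proposition 3.1.* (i) Take $\eta_0=1$. Choose $k$ so large that $\mathbf P[\mathsf R_k^c]\le2^{-100k_0}$ and $r^{4a}\le2^{-pk_0}$. On $\mathsf R_k$, by Lemma 3.4 and (R2), each path of length at most $2^{ak_0}$ has a shadow which is either constant or covered by $O(r^{-2})$ squares of weight at most $2^{-pk_0}$. So the hypothesis of Lemma 3.6 holds if $C$ is large, and $C_*\le C_\infty$.

(ii) Fix $\theta'>0$, and choose $k_0$ with $\prod_{k\ge k_0}(1+2^{-ak/2})\le1+\theta'$. Monotonicity gives
$$T_\eta\le(1+\theta')T_{\eta'}\qquad\text{for }\eta'\le\eta\le(1+\theta')\eta'.\tag{3.3}$$
Let $F$ be a geometric progression of ratio $1+\theta'$ spanning $[2^{-pk_0},1]$. For $\theta$ small, the assumption and (3.3) give the hypothesis of Lemma 3.6 with constant $(1+\theta')C$. Hence $C_*\le(1+\theta')^2C$. $\square$

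*Proof of Proposition 3.2.* Fix $k_0$. Choose $\pi_0$ and $\eta_0$ so small that, with probability at least $1-2^{-101k_0}$:

- all chunks of radius $1/32$ centered in $B_3$ are good and have size at least $\eta_0$;
- all dyadic squares meeting $B_3$ with side in $[1/4,1]$ have weight greater than $\eta_0$.

On this event, both counts are at least $1$ for every path in the definition of $\mathsf L_k$. Using the frame at $(0,2)$, we get the hypothesis of Lemma 3.6 for a large $C$ which does not depend on $\mathcal G$. By the Borel–Cantelli lemma, a.s. each fixed chunk satisfies $\mathsf L_k$ for all large $k$.

Now cover $B_R$ by finitely many chunks of a radius $r'\le\rho/100$. Cut $P$ each time it has moved a distance $r'/2$, and apply $\mathsf L_k$ to the complete pieces. The resulting networks have lengths bounded below. For small $\eta$, the additive errors can thus be absorbed at the price of a factor $2$. Lemma 2.1 joins the networks into one which meets $B(P(0),\rho)$ and $B(P(1),\rho)$. Superadditivity gives both assertions with $C_0=2C_\infty$. $\square$

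*Proof of Corollary 3.3.* Positivity follows by applying Proposition 3.2(1) to the shadow of a geodesic between two disks. For the second assertion, apply the definition of $C_*$ in one large chunk. Its size is random but tight, and by (3.3) the convergence is uniform over ranges of $\eta$ of bounded ratio. $\square$

## 4. There are no shortcuts

### 4.1. Main statement

**Proposition 4.1.** *Let $O_1,O_2$ be disjoint closed disks with rational centers and radii, and let $0<c'<C_*$. Then $\mathbf P[T_\eta(O_1,O_2)\ge c'D(O_1,O_2)]\to1$ as $\eta\to0$.*

We argue by contradiction in three steps.

1. If the proposition fails, a shortcut of a fixed shape occurs with positive probability (Lemma 4.2).
2. A geodesic which visits a good chunk can be made to use such a shortcut (Lemma 4.3).
3. Geodesics therefore use many shortcuts, which lowers $C_*$ (Lemma 4.4).

### 4.2. Extracting a shortcut

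**Lemma 4.2.** *Suppose that Proposition 4.1 fails. Then there are a sequence $\eta_n\to0$, positive constants $G,L_1,p_0,\kappa$, a closed rectangle $V\subset B_{1/4}$, and points $u,v$ on opposite sides of $V$, with the following properties. The disks $O_u=\overline B(u,5\kappa)$ and $O_v=\overline B(v,5\kappa)$ are disjoint subsets of $B_{1/4}$. With*
$$\Delta=\min\{D(O_u,O_v),\ D(O_u\cup O_v,\partial B_{1/2})\},$$
*the following event $\mathsf S_n$, which is determined by $g|_{B_{1/2}}$, has probability at least $p_0$:*

- *$B(u,\kappa)$ and $B(v,\kappa)$ are joined in $V$ by a path of length at most $L_1$;*
- *they are also joined by a simple path $Y$ lying in the interior of a union of at most $(C_*\Delta-G)/\eta_n$ dyadic squares, each contained in $V$ and of weight at most $\eta_n$.*

*Proof.* Let $X$ be an independent standard Gaussian. The proposition also fails for $h+X$, for otherwise we could recover it for $h$ by conditioning on $X\in[-\theta,0]$ and using monotonicity. We work with $h+X$. After any dilation and change of coordinates, its restriction to $B_{1/2}$ has a law equivalent to that of $g|_{B_{1/2}}$.

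Along some sequence $\eta_n$, the event $T_{\eta_n}(O_1,O_2)\le c'D(O_1,O_2)$ has probability bounded below. On this event let $\gamma_n$ follow an optimal chain, spending time $\eta_n$ in each tile. By Proposition 3.2(1), the curves $\gamma_n$ and their durations are tight under the conditional law.

Pass to a limit in law jointly with the countably many distances between rational disks and circles. The limiting law of these distances is absolutely continuous with respect to the original one, and they determine $D$ by lower semicontinuity. We obtain a curve $\gamma\colon[0,\tau]\to\mathbf C$ from $O_1$ to $O_2$ with
$$D(\gamma(t),\gamma(t'))\le C_0|t-t'|,\qquad \tau\le c'D(\gamma(0),\gamma(\tau)).$$

Call a sub-curve a *bridge* if its real part, or its imaginary part, is nonconstant and attains its two extreme values at the two endpoints. Split $\gamma$ at a minimum of its real part. From there go to the last maximum of the real part, then to the last subsequent minimum, and so on. This gives a sequence of bridges followed by a piece with constant real part. Do the same backwards in time. Then repeat the procedure on the two remaining pieces with the imaginary part.

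Thus $\gamma$ is a concatenation of bridges and constant pieces with finitely many accumulation points. Since $\gamma$ is $D$-continuous, the triangle inequality gives a bridge $\gamma|_{[t,t']}$ with
$$t'-t\le c'D(\gamma(t),\gamma(t')).$$

Enclose this bridge in the interior of a rational rectangle, with its endpoints very close to rational points $u,v$ on opposite sides. For $\kappa$ small and $R$ large, lower semicontinuity gives $t'-t<C_*\Delta-2G$ for some $G>0$, where $\Delta$ is defined with $\partial B_R$ in place of $\partial B_{1/2}$.

There are countably many choices of these data, so one of them occurs with positive probability. The conditions are open. They therefore hold for $\gamma_n$ with probability bounded below, and the corresponding sub-chain provides $Y$. Rescale by a power of two and pass to $g$ by absolute continuity. Finally, take $L_1$ large. $\square$

### 4.3. Forcing a geodesic through the shortcut

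For the rest of this section we assume the conclusion of Lemma 4.2. We normalize $h$ by $h_{32}(0)=0$, and let $O_1,O_2\subset B_3$ be any disjoint closed disks. A geodesic means a geodesic from $O_1$ to $O_2$, parameterized by length.

We first choose constants. They do not depend on $O_1,O_2$ or $n$. Take $c_0\in(0,1)$ such that, with probability at least $1-\pi_0/3$, the field $g$ satisfies
$$D(\partial B_j,\partial B_{j+1})\ge c_0\ \ (j=2,3,5),\qquad \operatorname{fr}(0,8)\le1/c_0,\qquad D(\partial B_3,\partial B_{30})\le1/c_0.\tag{4.1}$$
Put $H=20C_0/c_0$.

Given $g$ outside $B_1$, the conditional law of $g|_{B_{1/2}}$ is equivalent to its unconditional law. So there is $p_1>0$ such that the following holds with probability at least $1-\pi_0/3$:

(4.2) every event for $g|_{B_{1/2}}$ of probability at least $p_0$ has conditional probability at least $p_1$.

Next we define an event $\mathsf E$ for $g$. It consists of four conditions, whose constants are chosen in order so that $\mathbf P[\mathsf E^c]\le\pi_0p_1/6$.

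**(E1)** Lemma 2.4 holds with $\ell=3/c_0$ and $\omega=c_0/2$, and radii in $[\rho_1,1/10]$.

For $x,y\in\partial B_3$ with $|x-y|\ge\rho_1/4$, choose disjoint *wires* $\Gamma_1,\Gamma_2$. The first is the circle $\partial B(u,2\kappa)$ together with an arc joining it to $x$. The second is defined likewise with $v$ and $y$. The arcs avoid $V$ and are radial outside $B_2$. By compactness, we can arrange for some $\kappa'\in(0,\kappa)$, independent of $x,y$, that
$$\operatorname{dist}(\Gamma_1,\Gamma_2),\quad\operatorname{dist}(\Gamma_1\setminus B(u,3\kappa),V),\quad\operatorname{dist}(\Gamma_2\setminus B(v,3\kappa),V)\ \ge\ \kappa'.$$
Put $d=\min(\kappa'/2,\rho_1/10)$.

**(E2)** Every path of diameter at least $d$ which meets $\overline B_3$ has length at least $\tau$, where $\tau\le c_0$.

Choose $K$ with $e^{-\xi K}L_1\le\tau/4$, and put $G'=e^{-\xi K}G/2$. Choose $\omega>0$ with $4\omega\le\tau/4$ and $3C_*H\omega\le G'$.

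**(E3)** Lemma 2.4 holds with $\ell=3He^{\xi K}/c_0$ and this $\omega$, and radii in $[\rho_2,1/10]$, where $\rho_2\le d/10$.

From now on $x,y$ range over a finite $\rho_2/10$-net of $\partial B_3$, and we cut off the wires at radius $3-\rho_2/10$. Put $\varpi=\rho_2/1000$, and let $W_i$ be the closed $5\varpi$-neighborhood of $\Gamma_i$. Cover each wire by finitely many disks $\overline B(z,\varpi/2)$ centered on it. We call the frames at these $(z,\varpi)$ the *skeleton*.

Fix smooth $[0,1]$-valued functions $\chi_V$ and $\chi_W$. The first equals $1$ on $V$ and is supported in $V^{\kappa'/10}$. The second equals $1$ within $4\varpi$ of the wires and is supported in $W_1\cup W_2$.

**(E4)** For all choices of $x,y$, the skeleton has total length at most $e^{\xi K'}\omega$, and $|(g,\chi_V)_\nabla|,|(g,\chi_W)_\nabla|\le K'$, where $K'$ is a large constant.

Let $\mathcal G$ be the event that (4.1) and (4.2) hold and that the conditional probability of $\mathsf E^c$, given $g$ outside $B_1$, is at most $p_1/2$. Then $\mathbf P[\mathcal G]\ge1-\pi_0$. The event $\mathcal G$ is determined by $g$ outside $B_1$. On it, $\mathsf E\cap\mathsf S_n$ has conditional probability at least $p_1/2$.

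Fix $s>0$ and set
$$\eta=se^{-\xi K}\eta_n.$$
We consider only chunks $b$ for which $B_{32}(b)$ lies in $B_{12}$ and avoids $O_1\cup O_2$. Such a chunk is a *candidate* if it is good, $s\le\mathfrak s(b)\le Hs$, and some geodesic meets $\overline B_1(b)$.

We call $b$ *useful* if $s\le\mathfrak s(b)\le Hs$, if $h^b$ satisfies the bounds in (4.1) on $D(\partial B_5,\partial B_6)$ and $\operatorname{fr}(0,8)$, and if the following holds. For every geodesic $P$ there are times $t_1<t_2$ with $P([t_1,t_2])\subset B_4(b)$, a simple path $Y\subset B_1(b)$, and a set $F$ of frame positions, such that:

- $F$ is taken from the finite list in (E3) and the skeletons, transferred to $b$;
- the disks $\overline B(z,\rho/2)$ for $(z,\rho)\in F$ contain $P(t_1)$ and $P(t_2)$, and their union with $Y$ is connected;
- we have
$$T_\eta(Y)+C_*\sum_{(z,\rho)\in F}\operatorname{fr}(z,\rho)\le C_*(t_2-t_1)-G's.\tag{4.3}$$

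**Lemma 4.3.** *Let $\widetilde h$ be obtained from $h$ by resampling in $B_1(b)$, given the field outside. There is a smooth $f$, supported in $B_3(b)$ and determined by $h$ outside $B_3(b)$, with the following property. If $b$ is a candidate for $h$ and $\widetilde h^b\in\mathsf E\cap\mathsf S_n$, then $b$ is useful for $h'=\widetilde h+f$.*

*Proof.* We use the coordinates of $b$ and measure lengths in units of $\mathfrak s(b)$. *Old* lengths refer to $\widetilde h$, and *new* lengths to $h'$.

*Step 1. Definition of $f$.* Put $\varphi=D(O_1,\overline B_3)$ and $\psi=D(O_2,\overline B_3)$. These are the same for all three fields. A path from $O_1$ to $O_2$ which meets $\overline B_2$ has length at least $\varphi+\psi+2c_0$, both for $h$ and for $\widetilde h$. Since $b$ is a candidate, this bounds $D_h(O_1,O_2)$ from below. Paths avoiding $\overline B_2$ are unaffected by the resampling. Hence
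$$D_{\widetilde h}(O_1,O_2)\ge\varphi+\psi+2c_0.\tag{4.4}$$

Let $x$ be the first point of the net such that paths from $O_1$ of length arbitrarily close to $\varphi$ first reach $\overline B_3$ within $\rho_2/10$ of $x$. Define $y$ likewise for $O_2$. Take two such nearly optimal paths $P_x,P_y$, which we may assume to be simple. By (4.1), their final portions inside $B_8$ have length at most $3/c_0$.

By (E1), some frame $F_x$ of old length at most $c_0/2$ surrounds all points within $3\rho_1/4$ of the end of $P_x$. If the end of $P_y$ were among these points, joining $P_x$ to $P_y$ along $F_x$ would contradict (4.4). Thus $|x-y|\ge\rho_1/4$, and the wires are defined.

Put $\lambda=se^{-\xi K}/\mathfrak s(b)\in[e^{-\xi K}/H,\,e^{-\xi K}]$ and
$$f=\xi^{-1}(\log\lambda)\chi_V-K'\chi_W.$$
Set $f=0$ in the cases where this is not defined. New lengths are at most old lengths. Outside $W_1\cup W_2$ they are at least $\lambda$ times old lengths.

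*Step 2. Every new geodesic meets both $W_1$ and $W_2$.* Consider $P_x$, $P_y$, the frames given by (E3) at their ends, the skeleton, and the path in $V$ given by $\mathsf S_n$. Their fills have connected union. By Lemma 2.1,
$$D_{h'}(O_1,O_2)\le\varphi+\psi+4\omega+\lambda L_1\le\varphi+\psi+\tau/2.$$
Let $P$ be a new geodesic. By (4.4), it meets the support of $f$. If $\sigma,\sigma'$ are its first and last times in $\overline B_3$, then $\sigma'-\sigma\le\tau/2$.

Suppose that $P$ avoids $W_2$. By (E2), it moves less than $d$ between time $\sigma$ and its first visit to the support of $f$. That visit must be to $W_1$, near its outer end. Hence $|P(\sigma)-x|\le\rho_1/4$, and the same holds for $P(\sigma')$.

So $P$ crosses $F_x$ both before $\sigma$ and after $\sigma'$. Rerouting along $F_x$ gives a path of old length at most $\varphi+\psi+\tau/2+c_0/2$, which contradicts (4.4). By symmetry, $P$ also meets $W_1$.

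*Step 3. The gain.* Let $t_1,t_2$ be the first and last times at which $P$ is in $W_1\cup W_2$. Since $t_2-t_1<c_0$, we have $P([t_1,t_2])\subset B_4$.

We claim that $t_2-t_1\ge\lambda\Delta$. Take a sub-path joining $W_1$ to $W_2$ which otherwise avoids both. If its ends lie in $O_u$ and $O_v$, its new length is at least $\lambda\Delta$. If not, one end is at distance at least $d$ from the support of $\chi_V$ and from the other set $W_i$. The new length is then at least $\tau\ge\lambda L_1\ge\lambda\Delta$.

The part of $P$ between its first visit to the frame at $(0,8)$ and time $t_1$ has new length at most $1/c_0$. Its old length is therefore at most $He^{\xi K}/c_0$. So (E3) provides a frame of length at most $\omega$ around $P(t_1)$, and the corresponding disk $\overline B(z,\rho/2)$ meets a wire. The same holds for $P(t_2)$.

Let $F$ consist of these two frames and the skeleton, and let $Y$ be given by $\mathsf S_n$. Since $Y$ crosses both circles of the wires, the connectedness condition holds.

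We now return to the original units. On $V$ we have $e^{\xi f}\le\lambda$, so the squares covering $Y$ have new weight at most $\mathfrak s(b)\lambda\eta_n=\eta$. Therefore
$$T_\eta(Y)\le se^{-\xi K}(C_*\Delta-G),\qquad t_2-t_1\ge se^{-\xi K}\Delta.$$
The frames in $F$ have total new length at most $3\omega Hs$. The choice of $\omega$ gives (4.3). $\square$

### 4.4. Counting shortcuts

Fix $\rho,\Lambda_0>0$, and write
$$Z=T_\eta(O_1^\rho,O_2^\rho),\qquad\Lambda=D(O_1,O_2),\qquad\Lambda'=D(O_1,\partial B_{10}).$$

**Lemma 4.4.** *There is $c\in(0,C_*)$, not depending on $O_1,O_2,\rho,\Lambda_0$, such that*
$$\lim_{s\to0}\limsup_{n\to\infty}\mathbf P\big[Z\ge(C_*-c)\Lambda,\ \Lambda_0\le\Lambda\le2\Lambda_0,\ \Lambda'\ge4\Lambda_0\big]=0.$$

*Proof.* Let $C_1=(3C_*+2)H/c_0$, take $c\le1/2$, and put $J=\lfloor c\Lambda_0/(C_1s)\rfloor$. For $0\le j\le J$, let $\mathcal A_j$ be the event in the statement with each inequality relaxed by $jC_1s$. On $\mathcal A_j$ we have $\Lambda_0/2\le\Lambda\le5\Lambda_0/2$, all geodesics stay in $B_{10}$, and
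$$C_*\Lambda-Z\le4c\Lambda_0.\tag{4.5}$$

*Step 1. There are many candidates.* Fix $\theta>0$, and choose $\rho'$ such that $D(O_1^{2\rho'},O_2^{2\rho'})\ge\Lambda/2$ with probability at least $1-\theta/2$. Apply Proposition 3.2(2), with $s$ in place of $\eta$, to the part of a geodesic between $O_1^{\rho'}$ and $O_2^{\rho'}$. Use chunks of radius much smaller than $\rho$, $\rho'$ and the radii of $O_1,O_2$.

This gives at least $\Lambda_0/(4C_0s)$ non-overlapping traversals of good chunks of size at least $s$. A traversal of $b$ has length at least $c_0\mathfrak s(b)$. So at most $\Lambda_0/(8C_0s)$ of them belong to chunks of size greater than $Hs$. A geodesic spends time at most $\mathfrak s(b)/c_0$ inside the frame at radius $8$ of $b$, so it traverses $b$ at most $c_0^{-2}$ times.

Consequently, for each small $s$ there is a deterministic finite set $\mathcal B$ of chunks with the following property. On $\mathcal A_j$, outside an event of probability $\theta$, at least $c_1\Lambda_0/s$ chunks of $\mathcal B$ are candidates, where $c_1=c_0^2/(8C_0)$.

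Let $\mathcal E_n$ be the event that all tiles meeting $B_{12}$ are smaller than every radius in $\mathcal B$, and that Corollary 3.3 holds in $B_{12}$ with a precision which is sufficiently small given $s$ and $\mathcal B$. Then $\mathbf P[\mathcal E_n]\to1$ as $n\to\infty$.

*Step 2. There are few useful chunks.* Work on $\mathcal A_j\cap\mathcal E_n$ and fix a geodesic $P$. We claim that each time $t$ lies in at most $m$ of the intervals $[t_1,t_2]$ of the useful chunks, where $m$ depends only on $H$ and $c_0$.

Indeed, all such chunks have $P(t)\in B_4(b)$, so there are boundedly many of each radius. If two radii differ by a factor of at least $32$, the annuli $B_6(b)\setminus B_5(b)$ are disjoint. Each annulus is crossed during $[t-Hs/c_0,t]$, at a cost of at least $c_0s$. This proves the claim.

If $N$ chunks of $\mathcal B$ are useful, we can therefore select at least $N/m$ disjoint intervals. Take simple shadows of the parts of $P$ between the selected intervals. For each selected interval, take its path $Y$ and shadows of its frames. The fills of these sets have connected union, so Lemma 2.1 gives a path from $O_1^\rho$ to $O_2^\rho$. By (4.3),
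$$Z\le C_*\Lambda-G'sN/m+s.$$
For small $s$, (4.5) then gives $N\le5mc\Lambda_0/(G's)$.

*Step 3. Comparison.* Let $b\in\mathcal B$, and suppose that we are in the situation of Lemma 4.3. The fields $h$ and $h'$ agree on the frame at radius $8$ of $b$, which has length at most $Hs/c_0$. Rerouting along it shows that $\Lambda$ and $\Lambda'$ change by at most $Hs/c_0$.

If both fields are in $\mathcal E_n$, their tiles outside $B_4(b)$ agree. Rerouting along a shadow of the same frame then gives $Z(h)\le Z(h')+2C_*Hs/c_0$. Thus $h\in\mathcal A_j$ implies $h'\in\mathcal A_{j+1}$.

Given that $b$ is a candidate for $h$ and $h\in\mathcal A_j$, the resampling succeeds with probability at least $p_1/2$. The field $\widetilde h$ has the law of $h$. Conditionally on the field outside $B_3(b)$, the function $f$ is deterministic, and by (E4) the Cameron–Martin density for adding it is bounded on $\mathsf E$. So there is a constant $C_2$, depending only on the constants of Section 4.3, such that
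$$\mathbf P[\mathcal A_j,\ b\text{ is a candidate}]\le C_2\,\mathbf P[\mathcal A_{j+1},\ \mathcal E_n,\ b\text{ is useful}]+C_2\,\mathbf P[\mathcal E_n^c].$$

Sum over $b\in\mathcal B$ and use Steps 1 and 2. For $j<J$,
$$\mathbf P[\mathcal A_j]\le\frac{5mC_2\,c}{c_1G'}\,\mathbf P[\mathcal A_{j+1}]+\theta+o_n(1).$$
Choose $c$ so that the coefficient is at most $1/2$. Iterating gives $\limsup_n\mathbf P[\mathcal A_0]\le2^{-J}+2\theta$. Let $s\to0$ and then $\theta\to0$. $\square$

*Proof of Proposition 4.1.* We show that Lemma 4.4 implies
$$\lim_{s\to0}\limsup_{n\to\infty}\mathbf P\big[\mathsf U(C_*-c,\theta,se^{-\xi K}\eta_n)^c\big]=0\qquad\text{for every small }\theta>0.\tag{4.6}$$
Proposition 3.1(ii) then gives $C_*\le C_*-c$, which is the desired contradiction.

Paths whose endpoints are within $\theta/2$ of each other have constant shadows. For the others, choose a finite family of triples $(O_1,O_2,U)$, where $O_1,O_2$ are disjoint closed disks of radius $\theta/10$ and $U$ is open. We require that every such $P\subset\overline B_2$ has a triple with
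$$P(0)\in O_1,\qquad P(1)\in O_2,\qquad P\cup O_1\cup O_2\subset U,\qquad U^{\theta/2}\subset P^\theta.$$

For each triple, take a smooth $f\ge0$ supported in $B_{10}$ which vanishes on $U$ and equals a large constant where $\theta/8\le\operatorname{dist}(\cdot,U)\le\theta/2$. The law of $h+f$ is equivalent to that of $h$, so Lemma 4.4 and Proposition 3.2 apply to $h+f$. Take $\rho=\theta/20$.

If $\operatorname{len}(P)\le1/\theta$, then $D_{h+f}(O_1,O_2)\le\operatorname{len}(P)\le1/\theta$. By making the constant large, we can ensure with high probability that $D_{h+f}(O_1,\partial B_{10})\ge4/\theta$. By Proposition 3.2(1), we can also ensure that no chain of cost at most $C_*/\theta$ starting in $O_1^\rho$ leaves $U^{\theta/2}$.

Apply Lemma 4.4 for finitely many values of $\Lambda_0$. With high probability it gives a $\theta$-shadow of $P$ whose cost for $h+f$ is at most $(C_*-c)\operatorname{len}(P)$. Since $f\ge0$, its cost for $h$ is no larger. This proves (4.6). $\square$

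## 5. Completion of the proof

It remains to connect a fixed point to a small circle around it.

**Lemma 5.1.** *Fix $z\in\mathbf C$ and $\theta>0$. Almost surely there is $\rho>0$ such that, for all small $\eta$, some continuum $K\ni z$ with $T_\eta(K)\le\theta$ meets every path from $B(z,\rho)$ to $\partial B(z,\theta)$.*

*Proof.* Let $b_j$ be the chunk of radius $2^{-j}$ nearest to $z$. Consider a frame at $(z,2^{-j}/8)$ and a path from $\partial B(z,2^{-j}/64)$ to $\partial B(z,2^{-j})$. By property 5 and the Borel–Cantelli lemma, a.s. for all large $j$ these can be chosen with length at most $j^a\mathfrak s(b_j)$.

Use the events $\mathsf U_k$ from the proof of Proposition 3.1(i). Almost surely, for all large $j$, the field $h^{b_j}$ satisfies $\mathsf U_k$ for every $k\ge\log_2j$, since the failure probabilities are summable in $j$. Using monotonicity when $\eta/\mathfrak s(b_j)$ is too large for these events to apply, we get $j^{-1/10}2^{-j}$-shadows of the five paths, of total cost
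$$O\big(j^a(\mathfrak s(b_j)+\eta j^p)\big).$$
For consecutive large $j$, these shadows form a connected set.

Almost surely, $\mathfrak s(b_j)$ and the weights of the squares of side $2^{-j}$ near $z$ are $2^{-j(\xi Q+o(1))}$. So for $j_1=\lceil2(\xi Q)^{-1}\log_2(1/\eta)\rceil$, the disk $\overline B(z,2^{-j_1})$ has cost $O(\eta)$.

Let $K$ be the union of this disk and the shadows for $j_0\le j\le j_1$. Its cost is at most $\theta$ if $j_0$ is large and $\eta$ is small. Take $\rho=2^{-j_0}/10$. $\square$

*Proof of Theorem 1.1.* Let $O_1,O_2$ be disjoint closed rational disks and let $\rho>0$. Apply Corollary 3.3 to a geodesic, and combine this with Proposition 4.1. Every sequence $\eta\to0$ then has a subsequence along which, a.s. for all such disks and all $\rho>0$,
$$\liminf T_\eta(O_1,O_2)\ge C_*D(O_1,O_2),\qquad\limsup T_\eta(O_1^\rho,O_2^\rho)\le C_*D(O_1,O_2).$$

Let $z\ne w$, and shrink the disks to $z$ and $w$. By lower semicontinuity, the first inequality gives $\liminf\epsilon^\xi d_\epsilon(z_\epsilon,w_\epsilon)\ge C_*D(z,w)$ whenever $z_\epsilon\to z$ and $w_\epsilon\to w$. The second inequality and a diagonal argument give one such sequence along which the limit is $C_*D(z,w)$. For $z=w$, take $z_\epsilon=w_\epsilon$ in a tile near $z$. This proves convergence in the lower semicontinuous sense.

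For fixed $z\ne w$ and small $\theta$, Lemma 5.1 gives
$$\epsilon^\xi d_\epsilon(z,w)\le T_\eta(B(z,\rho),B(w,\rho))+2\theta$$
for some $\rho>0$ and all small $\eta$. Together with the two inequalities above, this proves the second assertion. $\square$

## References

[AKKM] S. Andres, N. Kajino, K. Kavvadias, J. Miller. Two-sided heat kernel bounds for $\sqrt{8/3}$-Liouville Brownian motion. arXiv:2507.13269.

[AO] G. Alberti, M. Ottolini. On the structure of continua with finite length and Gołąb's semicontinuity theorem. *Nonlinear Anal.*, 2017.

[BK] J. van den Berg, H. Kesten. Inequalities for the time constant in first-passage percolation. *Ann. Appl. Probab.*, 1993.

[DD] J. Ding, A. Dunlap. Subsequential scaling limits for Liouville graph distance. *Comm. Math. Phys.*, 2020.

[DFGPS] J. Dubédat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun. Weak LQG metrics and Liouville first passage percolation. *Probab. Theory Related Fields*, 2020.

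[DG1] J. Ding, E. Gwynne. Tightness of supercritical Liouville first passage percolation. *J. Eur. Math. Soc.*, 2023.

[DG2] J. Ding, E. Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. *Proc. Lond. Math. Soc.*, 2023.

[DG3] J. Ding, E. Gwynne. Regularity and confluence of geodesics for the supercritical Liouville quantum gravity metric. *Probab. Math. Phys.*, 2024.

[DGS] J. Ding, E. Gwynne, A. Sepúlveda. The distance exponent for Liouville first passage percolation is positive. *Probab. Theory Related Fields*, 2021.

[DZZ] J. Ding, O. Zeitouni, F. Zhang. Heat kernel for Liouville Brownian motion and Liouville graph distance. *Comm. Math. Phys.*, 2019.

[GHPR] E. Gwynne, N. Holden, J. Pfeffer, G. Remy. Liouville quantum gravity with matter central charge in $(1,25)$: a probabilistic approach. *Comm. Math. Phys.*, 2020.

[GM1] E. Gwynne, J. Miller. Local metrics of the Gaussian free field. *Ann. Inst. Fourier*, 2020.

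[GM2] E. Gwynne, J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. *Invent. Math.*, 2021.

[HW] J. M. Hammersley, D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. *Quart. J. Math.*, 1962.

[Jan] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

[Mil] J. Miller. Tightness of approximations to the chemical distance metric for simple conformal loop ensembles. arXiv:2112.08335.

[OAI] OpenAI. The critical Liouville quantum sphere and geometric limits of FK maps at $q=4$. Preprint, 2026.

[Pf] J. Pfeffer. Weak Liouville quantum gravity metrics with matter central charge $c\in(-\infty,25)$. *Probab. Math. Phys.*, 2024.
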